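\documentclass[a4paper,11pt,twoside]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Db}{{\rm D}^{\rm b}}
\newcommand{\Perf}{{\rm Perf}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\RHom}{\mathbf{R}\Hom}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\HH}{\mathrm{H\!H}}
\newcommand{\Stab}{{\rm Stab}}
\newcommand{\Ku}{{\rm Ku}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\Spf}{{\rm Spf}}
\newcommand{\id}{{\rm id}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Htil}{\widetilde H}
\newcommand{\ka}{\mathcal{A}}
\newcommand{\kc}{\mathcal{C}}
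\newcommand{\kd}{\mathcal{D}}
\newcommand{\ke}{\mathcal{E}}
\newcommand{\kl}{\mathcal{L}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\kp}{\mathcal{P}}
\newcommand{\kt}{\mathcal{T}}
\newcommand{\ku}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}

\title{Algebraization Theorem for noncommutative K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{K3 surfaces, derived categories, deformations, stability conditions}

\subjclass[2020]{14F08, 14J28, 14A22, 14D15}

\begin{abstract}
We prove that a formal deformation of the derived category of a complex projective K3 surface comes from a smooth and proper dg category if and only if, along each irreducible component of the base, the lattice of classes which remain of Hodge type contains a positive definite plane. Thus, out of the $22$ formal moduli of the category, an algebraic family can have at most $20$, and the maximal algebraic germs are indexed by the rational positive planes in the algebraic Mukai lattice. The same holds for Kuznetsov components of cubic fourfolds. The proof rests on an obstruction, valid for Calabi--Yau categories of any positive dimension, which is expressed in terms of stability conditions.
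\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Whether a deformation of a K3 surface is algebraic can be read off from its period. The surface has $20$ formal moduli, and the algebraic families lie on the hypersurfaces where some class of positive square remains of type $(1,1)$.

The derived category $\Db(X)$ of a projective K3 surface $X$ has $22$ formal moduli, the two additional directions being the gerby and the noncommutative one. Toda \cite{Toda} described the first order deformations, and Macr\`i and Stellari \cite{MS} proved a Derived Torelli Theorem for them. They proposed to go further, and to compare families of such categories with families of Hodge structures on the Mukai lattice. Over Artin rings, the deformations of $\Db(X)$ are unobstructed. Over a base of positive dimension one meets the problem solved in this paper: \emph{which periods belong to actual families of smooth and proper categories?}

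\smallskip

To formulate the result we need some terminology, which is explained in detail in Sections \ref{subsec:setting} and \ref{subsec:periods}. Let $(R,\fm)$ be a complete local noetherian $\CC$-algebra with residue field $\CC$ and put $R_n:=R/\fm^{n+1}$. A \emph{formal deformation} $\kd_\bullet$ of $\Db(X)$ over $R$ is a compatible system of $R_n$-linear dg categories $\kd_n$ with $\kd_0=\Db(X)$. It is \emph{algebraizable} if there is a smooth and proper $R$-linear dg category $\kd$ with compatible equivalences $\kd\otimes_RR_n\cong\kd_n$. Smoothness is the essential requirement. Indeed, by the work of Blanc, Katzarkov and Pandit \cite{BKP}, any formal deformation comes from a proper dg algebra over $R$, but this algebra may be supported at the closed point.

Let $N(X)\subset\Htil(X,\ZZ)$ be the algebraic Mukai lattice, which has signature $(2,\rho(X))$. The Gauss--Manin connection attaches to $\kd_\bullet$ a linear map
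\[
\varpi:N(X)\longrightarrow\fm,
\]
the \emph{period}, such that $\varpi(v)=0$ is the equation of the locus where $v$ remains of Hodge type.

\begin{thm}\label{thm:main1}
Let $X$ be a complex projective K3 surface and let $\kd_\bullet$ be a formal deformation of $\Db(X)$ over $R$. Then the following are equivalent:
\begin{itemize}
\item[(i)] $\kd_\bullet$ is algebraizable.
\item[(ii)] For every minimal prime $\fp$ of $R$, the lattice
\[
N_\fp:=\{v\in N(X):\varpi(v)\in\fp\}
\]
contains a positive definite sublattice of rank two.
\end{itemize}
\end{thm}

For a deformation of the surface itself, $N_\fp$ contains the hyperbolic plane $H^0\oplus H^4$, and (ii) is the classical condition. In general the criterion behaves differently from Grothendieck's. The structure sheaf and an ample line bundle may both lift to a deformation which is not algebraizable, and there are algebraizable deformations to which no line bundle and no point lifts (Example \ref{ex:Groth}).

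The maximal irreducible algebraizable germs in the deformation space of $\Db(X)$ are therefore in bijection with the primitive positive definite sublattices of rank two in $N(X)$. There are infinitely many of them, and each is smooth of dimension $20$. This has the following consequence for families over varieties.

\begin{cor}\label{cor:20}
Let $\kc$ be a smooth and proper dg category over an irreducible affine variety $T$, having $\Db(X)$ as one of its closed fibres. Then the Kodaira--Spencer map of $\kc$ has rank at most $20$ at the generic point of $T$. For every $X$, there is such a family for which the rank is $20$.
\end{cor}

The familiar families of K3 categories, attached to cubic fourfolds or to Gushel--Mukai varieties, have $20$ moduli and carry a positive plane which is supplied by the ambient Fano variety. By Theorem \ref{thm:main1}, such a plane is present in every algebraic family through $\Db(X)$. No embedding in a projective variety, and no stability condition or polarization on the other fibres, is assumed.

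\smallskip

Let us compare this with earlier work. Kontsevich \cite{Kont} proposed geometric conditions under which the quantization of a projective Poisson manifold is algebraic, and pointed out that K3 surfaces do not satisfy them. Markman and Mehrotra \cite{MM} reconstructed $\Db(X)$ from a comonad on a moduli space of sheaves and, assuming a conjecture on hyperholomorphic sheaves, deformed it together with the moduli space. A construction of deformations of K3 categories through a higher categorical version of their comonad is reported in \cite[Example 5.9]{BMS}, and the same comonad is used in \cite{GZ} to prove the Derived Torelli Theorem for cubic fourfolds. So the existence of polarized families is not a surprise, and our proof that (ii) implies (i) borrows from \cite{MM} the idea of splitting the unit of the functor given by a universal family. The main new contribution is the converse, which excludes all the other periods and makes the criterion exact.

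\smallskip

The converse is mostly a consequence of the following statement, which is not specific to dimension two. It will be proved in Section \ref{subsec:proof2}.

\begin{thm}\label{thm:main2}
Let $\kd$ be a smooth and proper dg category over $\CC[[t]]$ whose generic fibre is non-zero and has Serre functor $[d]$, with $d>0$. Let $\sigma$ be a stability condition on the special fibre $\kd_0$ whose central charge $Z$ takes values in $\ZZ[i]$. Then there is an object of $\kd$ whose restriction to $\kd_0$ has non-real central charge.
\end{thm}

In Section \ref{sec:examples} we make the criterion explicit in Picard rank one and extend it to cubic fourfolds. We find that the Kuznetsov component of a very general cubic has no algebraic deformations, over a reduced base, other than those of the cubic.

\smallskip

We work over $\CC$. An \emph{$R$-linear category} is a small, pretriangulated, idempotent complete dg category over $R$, considered up to Morita equivalence. Tensor products and limits are derived. The category is \emph{smooth and proper} if it is of the form $\Perf(\Lambda)$, where the dg algebra $\Lambda$ is perfect over $R$ and over $\Lambda^{\rm op}\otimes_R\Lambda$. In this case a $\Lambda$-module is perfect if and only if it is perfect over $R$ (see \cite[Sect.\ 2]{TV}). Such categories have relative Serre functors, functors between them have both adjoints, and these constructions commute with base change.

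\section{Stability conditions and the generic fibre}\label{sec:generic}

In this section we prove Theorem \ref{thm:main2}. We first move a t-structure from the special fibre of a one-parameter family to the generic fibre, by a variant of Langton's elementary modifications \cite{Langton}. Related results for geometric families can be found in \cite{AP,BLMNPS,HMS}. The point is then that a non-zero smooth and proper Calabi--Yau category of positive dimension has no heart of finite length.

\subsection{Hearts on the generic fibre}\label{subsec:hearts}

Put $R:=\CC[[t]]$ and $K:=\CC((t))$, and let $\kd=\Perf(\Lambda)$ be smooth and proper over $R$. Base change $\iota^*:\kd\to\kd_0$ has a right adjoint $\iota_*$, and for $Q\in\kd_0$ the counit sits in a triangle
\begin{equation}\label{eqn:counit}
Q[1]\longrightarrow\iota^*\iota_*Q\longrightarrow Q.
\end{equation}
Let $\kd_K$ be the essential image of the functor $\kd\to\Perf(\Lambda\otimes_RK)$, $E\mapsto E_K$. Its morphism spaces are obtained from those of $\kd$ by inverting $t$, and it is the Verdier quotient of $\kd$ by the objects $E$ with $E_K=0$.

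We shall use Nakayama's lemma in two forms. First, $\RHom(E,F)$ is perfect over $R$ with reduction $\RHom(\iota^*E,\iota^*F)$. Hence it is represented by a complex of free modules placed in those degrees where the reduction has cohomology. Second, a derived $t$-complete $\Lambda$-module whose reduction belongs to $\kd_0$ is perfect over $R$, and so belongs to $\kd$.

Let $\ka\subset\kd_0$ be the heart of a bounded t-structure. We say that $F\in\kd$ is \emph{flat} if $\iota^*F\in\ka$. Denote by $\ka_K\subset\kd_K$ the full subcategory of objects isomorphic to $F_K$, for some flat $F$.

\begin{prop}\label{prop:heart}
Assume that $\ka$ is noetherian.

{\rm (i)} $\ka_K$ is the heart of a bounded t-structure on $\kd_K$, and $\kd_K=\Perf(\Lambda\otimes_RK)$.

{\rm (ii)} A flat object $F$ with $F_K=0$ is zero, and $[E_K]\mapsto[\iota^*E]$ is a well-defined homomorphism $K_0(\kd_K)\to K_0(\kd_0)$.
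\end{prop}

\begin{proof}
If $F$ and $F'$ are flat, then $\RHom(F,F')$ is a complex of free modules in non-negative degrees. Thus there are no negative Ext groups between objects of $\ka_K$. Moreover $\Hom(F,F)$ is torsion free, which gives the first assertion in (ii).

Let $E\in\kd$ be such that $\iota^*E$ has cohomology in degrees $[a,0]$, with $a<0$. Starting from $E^0:=E$, define
\[
Q^n:=H^0(\iota^*E^n),\qquad P^n:=\tau_{\leq-1}\iota^*E^n,
\]
and let $E^{n+1}$ be the fibre of the morphism $E^n\to\iota_*Q^n$ adjoint to the truncation $\iota^*E^n\to Q^n$. This truncation factors through $\iota^*\iota_*Q^n$. By \eqref{eqn:counit} and the octahedral axiom, there is a triangle
\[
Q^n\longrightarrow\iota^*E^{n+1}\longrightarrow P^n,
\]
and $\iota^*E^{n+1}\to\iota^*E^n$ is the composition of its second arrow with $P^n\to\iota^*E^n$. In particular, $\iota^*E^{n+1}$ has again cohomology in degrees $[a,0]$. It agrees with that of $P^n$ in degrees $\leq-2$, and we have an exact sequence
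\[
0\to H^{-1}(P^{n+1})\to H^{-1}(P^n)\to Q^n\to Q^{n+1}\to0.
\]
Since $\ka$ is noetherian, there is an $m$ such that $Q^n\to Q^{n+1}$ is an isomorphism for $n\geq m$. For these $n$, the morphism $P^{n+1}\to P^n$ is an isomorphism too.

Let $E'$ be the homotopy limit of the tower $(E^n)$ in the category of all $\Lambda$-modules. It is derived $t$-complete. On underlying complexes $\iota^*$ is the cone of $t$, so it commutes with limits. Therefore
\[
\iota^*E'\cong\lim_n\iota^*E^n\cong\lim_nP^n\cong P^m.
\]
It follows that $E'\in\kd$ and that the cone $F$ of $E'\to E^m$ is flat, with $\iota^*F\cong Q^m$. As $E^m_K\cong E_K$, we obtain a triangle $E'_K\to E_K\to F_K$, where $\iota^*E'$ has cohomology in degrees $[a,-1]$.

By induction on the amplitude, for any $E\in\kd$ the object $E_K$ has a finite filtration with successive factors $(F_j)_K[-j]$, where the $F_j$ are flat and $j$ increases. By \cite[Lemma 3.2]{Br1}, $\ka_K$ is the heart of a bounded t-structure. A triangulated category with a bounded t-structure is idempotent complete \cite{LC}, and this completes the proof of (i).

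The construction also shows that $[E]-\sum_j(-1)^j[F_j]$ lies in $\iota_*K_0(\kd_0)$, on which $\iota^*$ vanishes by \eqref{eqn:counit}. If $E_K=0$, then its cohomology objects $(F_j)_K$ vanish. Hence all the $F_j$ are zero and $[\iota^*E]=0$. This proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main2}}\label{subsec:proof2}

Suppose that $Z(\iota^*E)\in\RR$ for all $E\in\kd$. Since $Z$ takes values in $\ZZ[i]$, the heart $\ka$ of $\sigma$ is noetherian \cite[Prop.\ 5.0.1]{AP}, and Proposition \ref{prop:heart} applies. If $F\neq0$ is flat, then $\iota^*F$ is a non-zero object of $\ka$ with real central charge. So $F_K\mapsto-Z(\iota^*F)$ is an additive function on $\ka_K$ which takes positive integral values on non-zero objects. Consequently every object of $\ka_K$ has finite length.

As $\kd_K\neq0$, there is a simple object $A\in\ka_K$. Let $J$ be its injective hull in the Grothendieck category ${\rm Ind}(\ka_K)$. The functor $h:=\Hom(-,J)$ is exact on $\ka_K$. For a simple object $A'$ we have $h(A')=\Hom(A',A)$. Hence $h$ takes finite-dimensional values and $h(A)\neq0$. It follows that
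\[
E\longmapsto h(H^0(E))
\]
is a non-zero contravariant cohomological functor of finite type on $\kd_K$. The category $\kd_K$ is smooth and proper over $K$, so it is Ext-finite, idempotent complete and strongly generated. By \cite[Thm.\ 1.3]{BvdB}, the functor is represented by an object $I\neq0$.

We have $\Hom(E,I)=0$ for every $E$ with cohomology in negative degrees, so $I$ has no cohomology in negative degrees. Serre duality now gives
\[
\Hom(I,I)^\vee\cong\Hom(I[-d],I)=h(H^{-d}(I))=0,
\]
which is a contradiction.\hfill$\Box$

\section{Formal deformations}\label{sec:formal}

This section contains the proof of Theorem \ref{thm:main1}. After recalling the deformation theory of $\Db(X)$ and defining the period, we show in Section \ref{subsec:moduli} that a positive plane makes a deformation algebraizable. The remaining steps are carried out in Section \ref{subsec:proof1}.

\subsection{The universal deformation and its endofunctors}\label{subsec:setting}

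Let $\kd_0:=\Db(X)$ and $N:=N(X)$. The Mukai pairing satisfies $(v(E),v(F))=-\chi(E,F)$. The Serre functor of $\kd_0$ is $[2]$, and the non-zero groups $\HH^k(\kd_0)\cong\HH_{2-k}(\kd_0)$ have dimensions $1,22,1$, for $k=0,2,4$. The Chern character embeds $N\otimes\CC$ in $\HH_0(\kd_0)$.

The vectors $\Omega\in N\otimes\CC$ whose real and imaginary parts span a positive plane form two connected components, exchanged by complex conjugation. Let $\kp^+$ be the distinguished one, and let $\kp_0^+\subset\kp^+$ be the complement of the hyperplanes $\delta^\perp$, for $\delta\in N$ with $\delta^2=-2$. We need the following known results (see \cite[Thm.\ 1.1]{Br2} for (i) and \cite[Sects.\ 4--7]{BM} for the others).

\begin{thm}\label{thm:known}{\bf (Bridgeland, Mukai, Yoshioka, Bayer--Macr\`i)}

{\rm (i)} There is a connected component $\Stab^\dagger$ of the space of stability conditions on $\kd_0$ on which the map $\sigma\mapsto\Omega_\sigma$, defined by $Z_\sigma=(\Omega_\sigma,-)$, is a covering of $\kp_0^+$.

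{\rm (ii)} Let $v\in N$ be primitive with $v^2>0$ and let $\sigma\in\Stab^\dagger$ be generic. The moduli space $M=M_\sigma(v)$ of stable objects is a projective hyperk\"ahler manifold of dimension $v^2+2$. If $\ke$ is the twisted universal object, the determinant of $\RHom(\ke,-)$ defines, up to a sign, a Hodge isometry $\theta:v^\perp\to H^2(M,\ZZ)$, where $v^\perp$ is taken in the full Mukai lattice. If the objects of $M$ are semistable for some $\tau\in\Stab^\dagger$, then $\theta({\rm Im}(-\Omega_\tau/Z_\tau(v)))$ is nef.

{\rm (iii)} If $e\in N$ is primitive and isotropic, there are a twisted projective K3 surface $(X',\alpha)$ and an equivalence $\kd_0\cong\Db(X',\alpha)$ sending $\pm e$ to the class of a point.
\end{thm}

The deformation theory of $\kd_0$ over Artin rings is well understood, and we summarize it as follows.

\begin{prop}\label{prop:universal}
The deformations of $\kd_0$ over local Artin $\CC$-algebras are smooth and proper, and are prorepresented by $B:=\CC[[t_1,\ldots,t_{22}]]$. The universal formal deformation $\ku_\bullet$ has a compatible system of generators.
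\end{prop}

\begin{proof}
By \cite[Sect.\ 5.3]{Lurie} (see also the introduction of \cite{BKP}), the deformation functor is a subfunctor of a formal moduli problem with tangent complex $\HH^*(\kd_0)[2]$. Since $\HH^1(\kd_0)=\HH^3(\kd_0)=0$, the latter is prorepresented by $B$ on ordinary Artin rings. Its universal element is an action on $\kd_0$ of $\CC[u_1,\ldots,u_{22}]$, with $u_j$ of degree $2$. Each $u_j$ acts nilpotently on each object. Hence the Koszul complex of the $u_j$ on a generator is again a generator, and it lifts compatibly to all orders. Thus the universal element is an actual deformation. This is the argument of \cite[Thms.\ 1.1 and 1.2]{BKP}, which is written there for one variable.

Finally, let $\Gamma$ be a dg algebra over an Artin ring $A$. A $\Gamma$-module is compact as soon as its reduction is, because every module $P$ has a functorial finite filtration with factors $P\otimes_A\CC$. So smoothness and properness are inherited from $\kd_0$.
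\end{proof}

Every formal deformation over $R$ is thus induced from $\ku_\bullet$ by a unique local homomorphism $B\to R$. As the Hochschild groups of $\kd_0$ are concentrated in even degrees, those of any deformation, formal or algebraic, are free modules of the same ranks. For the same reason the isomorphism between $[2]$ and the Serre functor of $\kd_0$ lifts, and the lift is an isomorphism by Nakayama's lemma.

\smallskip

We now rephrase algebraizability. The discussion applies to any compatible system $\kc_\bullet$ of smooth and proper $R_n$-linear categories. By \emph{objects} of $\kc_\bullet$, and \emph{functors} between such systems, we mean compatible systems of objects and functors, i.e.\ objects in the limit of the corresponding categories. We shall freely use the equivalence $\Perf(R)\cong\lim_n\Perf(R_n)$.

\begin{definition}\label{def:elementary}
An endofunctor of $\kc_\bullet$ is \emph{elementary} if it has the form $\RHom(P,-)\otimes Q$, for two objects $P$ and $Q$ of $\kc_\bullet$. We denote by $\kt(\kc_\bullet)$ the thick subcategory of the category of endofunctors generated by the elementary ones.
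\end{definition}

\begin{lem}\label{lem:criterion}
The system $\kc_\bullet$ is algebraizable if and only if $\id\in\kt(\kc_\bullet)$.
\end{lem}

\begin{proof}
The condition is necessary by the definition of smoothness. Assume that it holds. Only finitely many objects are involved; let $G=(G_n)$ be their direct sum. Then $\id$ lies in the thick subcategory generated by $\RHom(G,-)\otimes G$. Evaluating on the objects of $\kc_n$, we see that $G_n$ is a generator. The dg algebra $\Gamma:=\lim_n\RHom(G_n,G_n)$ is perfect over $R$, and $\Perf(\Gamma\otimes_RR_n)\cong\kc_n$ compatibly. The exact functor $\Phi\mapsto\lim_n\RHom(G_n,\Phi(G_n))$, with values in $\Gamma$-bimodules, sends $\id$ to $\Gamma$ and $\RHom(G,-)\otimes G$ to $\Gamma\otimes_R\Gamma$. Hence $\Gamma$ is smooth.
\end{proof}

\subsection{Periods and lifting of objects}\label{subsec:periods}

The periodic cyclic homology in degree zero of $\ku_\bullet$ is a free $B$-module $H$, with a filtration $F^1\subset F^0\subset H$ whose graded pieces are $\HH_2$, $\HH_0$ and $\HH_{-2}$. It carries Getzler's flat connection (see \cite{Getzler,Sheridan}, and \cite{Iwanari} for the resulting period maps). The connection is functorial and compatible with base change between power series rings. Its symbol in the direction $\kappa\in\HH^2(\kd_0)$ is, up to a sign, the action of $\kappa$ on Hochschild homology. The Chern character of an object is horizontal and lies in $F^0$.

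\begin{definition}\label{def:period}
Fix an isomorphism $H/F^0\cong B$. For $v\in N$, let $\varpi(v)\in B$ be the image of the horizontal section which extends the Chern character of $v$. The \emph{period} of a formal deformation over $R$ is the composition of $\varpi$ with $B\to R$, and is again denoted by $\varpi$.
\end{definition}

For a sublattice $L\subset N$, we write $B_L$ for the quotient of $B$ by the ideal generated by $\varpi(L)$. An object $E\in\kd_0$ is \emph{simple} if $\Hom(E,E)=\CC$ and $\Ext^{<0}(E,E)=0$. Part (iii) below is a form of the semiregularity theorem.

\begin{lem}\label{lem:lift}
{\rm (i)} If $v_1,\ldots,v_r\in N$ are linearly independent, then $\varpi(v_1),\ldots,\varpi(v_r)$ are part of a regular system of parameters of $B$.

{\rm (ii)} If $R$ is a power series ring and $E\in\kd_0$ lifts to an object of $\kd_\bullet$, then $\varpi(v(E))=0$ in $R$.

{\rm (iii)} Let $E\in\kd_0$ be simple, with $v:=v(E)\neq0$, and let $A'\to A$ be a surjection of local Artin $B_{\ZZ v}$-algebras. Then any lift of $E$ over $A$ extends over $A'$.
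\end{lem}

\begin{proof}
The linear term of $\varpi(v)$ is $\kappa\mapsto\pm\kappa\cdot v\in\HH_{-2}(\kd_0)$. The pairing $\HH^2\times\HH_0\to\HH_{-2}$ is identified with the product $\HH^2\times\HH^2\to\HH^4$, which is perfect by Serre duality. This gives (i), while (ii) follows from the properties of the Chern character recalled above.

For (iii), consider the functor $D$ of deformations of the pair $(\kd_0,E)$. Relative to $B$, it has tangent space $\Ext^1(E,E)$, of dimension $k$ say, and obstruction space $\Ext^2(E,E)\cong\CC$. Hence it is prorepresented by $B[[x_1,\ldots,x_k]]/(f)$, for a single equation $f$. The first order obstruction in the direction $\kappa$ is the value $\kappa_E\in\Ext^2(E,E)$ of $\kappa$ on $E$ (see \cite{Lowen}). Its image under the isomorphism $\Ext^2(E,E)\to\HH_{-2}(\kd_0)$ is $\kappa\cdot v$. So $f$ has a non-zero linear term, proportional to that of $\varpi(v)$, and $D$ is formally smooth. By (ii), $D$ maps to $\Spf(B_{\ZZ v})$. This is a morphism between smooth formal germs which is surjective on tangent spaces, and therefore it is smooth.
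\end{proof}

\subsection{Moduli spaces and algebraization}\label{subsec:moduli}

Our next goal is the following.

\begin{prop}\label{prop:alg}
Let $\kd_\bullet$ be a formal deformation of $\kd_0$ over $R$ whose period vanishes on a positive definite sublattice of rank two. Then $\kd_\bullet$ is algebraizable.
\end{prop}

One positive class will give a moduli space, and the other one a line bundle on it. There may be $(-2)$-classes orthogonal to both, so we cannot expect this line bundle to be ample.

\begin{lem}\label{lem:nef}
Let $v,w\in N$ be orthogonal classes of positive square, with $v$ primitive. There is a generic $\sigma\in\Stab^\dagger$ such that $\theta(w)$ or $-\theta(w)$ is nef and big on $M_\sigma(v)$.
\end{lem}

\begin{proof}
Changing the sign of $w$, we may assume that $v+iw\in\kp^+$. Fix a compact neighbourhood $U\subset\kp^+$ of this vector. Let $\Sigma$ be the set of $a\in N\setminus\QQ v$ such that $a^2\geq-2$ and $|(\Omega,a)|\leq|(\Omega,v)|$, for some $\Omega\in U$. The orthogonal complement of a positive plane is negative definite, so $\Sigma$ is finite. Choose $u\in N\otimes\RR$ which is orthogonal to $v$ and to no element of $\Sigma$. For a small $\epsilon>0$ and $0<s\leq\epsilon$, the vector
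\[
\Omega_s:=v+i(w+su)
\]
lies in the interior of $U$ and satisfies $(\Omega_s,a)\notin\RR$, for all $a\in\Sigma$. In particular $\Omega_s\in\kp_0^+$, and we can lift this path to a path $\sigma_s$ in $\Stab^\dagger$.

Suppose that an object of class $v$ is strictly $\sigma_s$-semistable, and let $a$ be the class of one of its stable factors. Then $a^2\geq-2$, and $(\Omega_s,a)$ is a real number strictly between $0$ and $(\Omega_s,v)=v^2$. Since $v$ is primitive, $a\notin\QQ v$. So $a\in\Sigma$, which is impossible. The same argument applies in a neighbourhood of the path. As stability is open and semistability is closed, the stable objects of class $v$ are the same for all $\sigma_s$ and for a nearby generic $\sigma$. By Theorem \ref{thm:known}(ii), $-\theta(w+su)$ is nef on $M_\sigma(v)$. Hence $-\theta(w)$ is nef, and it is big because its Beauville--Bogomolov square is positive.
\end{proof}

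\begin{proof}[Proof of Proposition \ref{prop:alg}]
Choose primitive orthogonal classes $v,w\in N$ of positive square with $\varpi(v)=\varpi(w)=0$. By Theorem \ref{thm:known}(ii) they are classes of simple objects, and by Lemma \ref{lem:lift}(iii) these lift to objects $E_v$ and $E_w$ of $\kd_\bullet$. Let $M:=M_\sigma(v)$ be as in Lemma \ref{lem:nef} and put $m:=\dim M\geq4$.

\smallskip

\noindent{\it Step 1: the formal moduli space.} By \cite[Thm.\ 3.6 and Cor.\ 3.22]{TV}, the stack of simple objects of $\kd_n$ is a $\mathbb{G}_m$-gerbe over an algebraic space locally of finite type over $R_n$, compatibly with base change. Let $M_n$ be the open subspace whose closed fibre is $M$. It is a proper scheme over $R_n$, and it is smooth by Lemma \ref{lem:lift}(iii).

Let $\ke$ be the universal object on the gerbe over $M_\bullet$. The perfect complex $W:=\RHom(E_v,\ke)$ has weight $1$ and rank $-v^2\neq0$. Perfect complexes of weight $0$ descend to $M_\bullet$, so we obtain a functor
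\[
\Psi:\kd_\bullet\longrightarrow\Perf(M_\bullet),\qquad P\longmapsto\RHom(\ke,P)\otimes W.
\]
Since $(v,w)=0$, the determinant of $\RHom(\ke,E_w)$ has weight $0$ and descends as well. Its class on $M$ is $\pm\theta(w)$. By the base point free theorem, a suitable positive or negative power of it is a line bundle $\kl$ on $M_\bullet$ such that $\kl_0$ is big and globally generated.

\smallskip

\noindent{\it Step 2: an algebraic surface.} Let $S_0\subset M$ be the intersection of $m-2$ general divisors in $|\kl_0|$. It is a smooth surface. By Kawamata--Viehweg vanishing, $H^j(M,\kl_0^{-k})=0$ for $j<m$ and $k>0$. The Koszul resolution of $\ko_{S_0}$ then shows that $S_0$ is connected and that the restriction map
\begin{equation}\label{eqn:inj}
H^2(M,\ko_M)\longrightarrow H^2(S_0,\ko_{S_0})
\end{equation}
is injective. The canonical bundle $\kl_0^{m-2}|_{S_0}$ is nef and big, so $S_0$ is a minimal surface of general type.

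Since $H^1(M,\kl_0)=0$, the equations of $S_0$ lift compatibly to all $M_n$. They define a formal deformation $S_\bullet\subset M_\bullet$ of $S_0$. By a theorem of Artin, a formal deformation of a minimal surface of general type comes from a smooth and proper algebraic space $S$ over $R$. Indeed, the canonical model is algebraized by Grothendieck's theorem, and the functor of its simultaneous resolutions is representable (see \cite{Ar1} and \cite[Example 5.5]{Ar2}). The category $\Perf(S)$ has a generator \cite[Tag 09IY]{Stacks}, whose exterior square generates $\Perf(S\times_RS)$. Hence $\Perf(S)$ is smooth and proper over $R$, and
\begin{equation}\label{eqn:idS}
\id\in\kt(\Perf(S_\bullet)).
\end{equation}
Let $\Phi:\kd_\bullet\to\Perf(S_\bullet)$ be the composition of $\Psi$ with the restriction to $S_\bullet$.

\smallskip

\noindent{\it Step 3: a non-zero trace.} Take a simple object $P\in\kd_0$ and $g\in\Ext^2(P,P)$ with Serre trace $\Tr(g)=1$. We claim that
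\begin{equation}\label{eqn:trace}
0\neq\tr(\Phi_0(g))\in H^2(S_0,\ko_{S_0}).
\end{equation}
By \eqref{eqn:inj}, it is enough to prove the same for $\Psi_0$. The class $[g]\in\HH_{-2}(\kd_0)$ is non-zero, because the Serre trace factors through it. So it corresponds to a generator $\xi$ of the $(0,2)$-part of the Mukai lattice. By functoriality, $\Psi_0$ sends $[g]$ to $[\Psi_0(g)]\in\HH_{-2}(M)$. Under the Hochschild--Kostant--Rosenberg isomorphism, twisted by the square root of the Todd class, the component of the latter class in $H^2(M,\ko_M)$ is $\tr(\Psi_0(g))$.

By \cite[Thm.\ 1.2]{MS}, this twisted isomorphism intertwines the actions of any Fourier--Mukai functor on Hochschild homology and on singular cohomology. Thus $\tr(\Psi_0(g))$ is the degree two component of the cohomological transform of $\xi$. For $a\in v^\perp$ the class $\RHom(\ke,a)$ has rank zero, so the degree two component of the transform of $a$ is $\pm{\rm rk}(W)\,\theta(a)$. As $\xi\in v^\perp\otimes\CC$ and $\theta$ is injective, the claim follows.

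\smallskip

\noindent{\it Step 4: splitting the unit.} By \eqref{eqn:trace} and Serre duality, there is $s_0\in H^0(S_0,\omega_{S_0})$ with $\int_{S_0}s_0\cdot\tr(\Phi_0(g))\neq0$. The Hodge groups of $S_n$ over $R_n$ are free and commute with base change \cite[Thm.\ 5.5]{Deligne}. Hence $s_0$ lifts to a section $s$ of the relative canonical bundle $\omega$ of $S_\bullet$.

Let $\Phi_L$ and $\Phi_R$ be the adjoints of $\Phi$. The relative Serre functors of $\kd_\bullet$ and $\Perf(S_\bullet)$ are $[2]$ and $(-)\otimes\omega[2]$, so Serre duality identifies $\Phi_L$ with $\Phi_R((-)\otimes\omega)$. Consider the composition
\[
c:\ \id\xrightarrow{\ \eta\ }\Phi_R\circ\Phi\xrightarrow{\ s\ }\Phi_R(\Phi(-)\otimes\omega)=\Phi_L\circ\Phi\xrightarrow{\ \varepsilon\ }\id,
\]
where $\eta$ is the unit and $\varepsilon$ is the counit. Its reduction $c_0\in\HH^0(\kd_0)$ is a scalar. By the construction of the identification of the adjoints, for every morphism $\varphi:P\to\Phi_R(\Phi(P)\otimes\omega)[2]$ in $\kd_0$ we have
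\[
\Tr(\varepsilon[2]\circ\varphi)=\Tr_{S_0}(\varphi'),
\]
where $\varphi':\Phi(P)\to\Phi(P)\otimes\omega[2]$ is adjoint to $\varphi$. Take $\varphi=(s\circ\eta)[2]\circ g$. Then $\varphi'=s_0\circ\Phi_0(g)$, and we get
\[
c_0=\Tr(c_0\,g)=\int_{S_0}s_0\cdot\tr(\Phi_0(g))\neq0.
\]
By Nakayama's lemma $c$ is an isomorphism, so $\id$ is a direct summand of $\Phi_R\circ\Phi$.

For objects $P'$ and $Q'$ of $\Perf(S_\bullet)$, we have
\[
\Phi_R\circ(\RHom(P',-)\otimes Q')\circ\Phi\cong\RHom(\Phi_L(P'),-)\otimes\Phi_R(Q'),
\]
which is elementary. Therefore \eqref{eqn:idS} implies that $\Phi_R\circ\Phi$, and hence $\id$, belongs to $\kt(\kd_\bullet)$. We conclude by Lemma \ref{lem:criterion}.
\end{proof}

\subsection{Change of base and the proof of Theorem \ref{thm:main1}}\label{subsec:proof1}

Different components of $\Spec(R)$ may carry different positive planes, and $R$ may be non-reduced. To deal with this, let $\Lambda$ be the endomorphism algebra of the system of generators in Proposition \ref{prop:universal}. It is perfect over $B$. For a formal deformation $\kd_\bullet$ over $R$, put $\Lambda_R:=\Lambda\otimes_BR$. Since each $\Lambda_{R_n}$ is smooth and proper, the endofunctors of $\kd_\bullet$ are the $\Lambda_R$-bimodules which are perfect over $R$, and the identity is $\Lambda_R$. The elementary ones are the bimodules $P\otimes_RQ$, where $P$ is a left and $Q$ is a right $\Lambda_R$-module, both perfect over $R$. We write $\kt_R:=\kt(\kd_\bullet)$.

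\begin{lem}\label{lem:push}
Let $f\in\fm$ be a non-zero-divisor and put $R':=R/(f)$. Then restriction of scalars sends $\kt_{R'}$ to $\kt_R$.
\end{lem}

\begin{proof}
Let $P\otimes_{R'}Q$ be elementary over $R'$. The modules $P$ and $Q$ are perfect over $R$ too. There is a triangle of $\Lambda_{R'}$-modules
\[
P[1]\longrightarrow P\otimes_RR'\longrightarrow P\xrightarrow{\ h\ }P[2].
\]
The complex $\RHom(P,P)$ is perfect over $R'$, so $h^k=0$ for $k\gg0$. The cone of $h^k$ is an iterated extension of shifts of the cone of $h$, and it has $P[1]$ as a direct summand. Thus $P$ lies in the thick subcategory generated by $P\otimes_RR'$. Tensoring with $Q$ over $R'$, we see that $P\otimes_{R'}Q$ lies in the thick subcategory generated by $P\otimes_RQ$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:main1}.} We begin by showing that (ii) implies (i). For each minimal prime $\fp$, choose a positive definite sublattice $L\subset N_\fp$ of rank two, with basis $v,w$. By Proposition \ref{prop:alg} and Lemma \ref{lem:criterion}, $\Lambda_{B_L}\in\kt_{B_L}$. The sequence $\varpi(v),\varpi(w)$ is regular in $B$, so two applications of Lemma \ref{lem:push} give $\Lambda\otimes_BB_L\in\kt_B$. Tensoring with $R$ over $B$, we obtain
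\[
\Lambda_R\otimes_RC_\fp\in\kt_R,
\]
where $C_\fp$ is the Koszul complex over $R$ of the elements $\varpi(v),\varpi(w)\in\fp$.

The perfect complexes $C$ over $R$ with $\Lambda_R\otimes_RC\in\kt_R$ form a thick subcategory. It contains $\bigoplus_\fp C_\fp$, whose support is all of $\Spec(R)$. By the theorem of Hopkins and Neeman \cite{Neeman}, a perfect complex with full support over a noetherian ring generates $\Perf(R)$. Hence $\Lambda_R\in\kt_R$, and $\kd_\bullet$ is algebraizable.

\smallskip

Conversely, assume (i) and fix a minimal prime $\fp$. Algebraizability is preserved by base change, so we may replace $R$ by the domain $R/\fp$. Put $L:=N_\fp=\ker(\varpi)$, which is a primitive sublattice of $N$. If $R=\CC$, then $L=N$ and we are done.

Otherwise, we can reduce to $R=\CC[[t]]$ without changing $L$. Indeed, $R$ is finite over a subring $R'=\CC[[x_1,\ldots,x_r]]$. Each of the countably many non-zero elements $\varpi(v)$ has a non-zero multiple in $R'$. Since $\CC$ is uncountable, there is a line through the origin of $\Spec(R')$ on which none of these multiples vanishes identically. The normalization of an irreducible curve in $\Spec(R)$ lying over this line gives the required homomorphism $R\to\CC[[t]]$.

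So let $\kd$ be smooth and proper over $\CC[[t]]$. Its generic fibre has Serre functor $[2]$, and it is non-zero because its $\HH_0$ has dimension $22$. By Lemma \ref{lem:lift}(ii),
\begin{equation}\label{eqn:inL}
v(\iota^*E)\in L\qquad\text{for all }E\in\kd.
\end{equation}
As $N$ has two positive directions, it suffices to prove that $L^\perp\subset N$ is negative definite. There are two cases to exclude.

Suppose first that there is $y\in L^\perp$ with $y^2>0$. The lattice $y^\perp\subset N$ has exactly one positive direction, and the hyperplanes orthogonal to its $(-2)$-classes are locally finite in its positive cone. Hence there is $x\in y^\perp$ with $x^2>0$ which lies on none of them. Up to changing the sign of $x$, we have $x+iy\in\kp_0^+$. By Theorem \ref{thm:known}(i), there is a stability condition on $\kd_0$ with central charge $Z=(x+iy,-)$. This takes values in $\ZZ[i]$ and is real on $L$. Then \eqref{eqn:inL} contradicts Theorem \ref{thm:main2}.

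Suppose now that $L^\perp$ is negative semi-definite and degenerate. A primitive vector $e$ in its radical is isotropic and belongs to $(L^\perp)^\perp=L$. By Theorem \ref{thm:known}(iii), we may identify $\kd_0$ with $\Db(X',\alpha)$ in such a way that $\pm e$ is the class of a point. All the classes in $L$ are orthogonal to $e$, i.e.\ they have rank zero. Apply Proposition \ref{prop:heart} to the heart of twisted coherent sheaves. If $G$ is a generator of $\kd$, then $G_K$ is an iterated extension of shifts of objects $(F_j)_K$, for finitely many flat $F_j$. By \eqref{eqn:inL}, the $\iota^*F_j$ are torsion sheaves. Choose a point $p\in X'$ outside their supports. Since $e\in L$, Lemma \ref{lem:lift}(iii) shows that $\ko_p$ lifts to all orders, and hence to a flat object $P\in\kd$. By Nakayama's lemma $\RHom(F_j,P)=0$ for all $j$. Therefore $\RHom(G_K,P_K)=0$ and $P_K=0$, which contradicts Proposition \ref{prop:heart}(ii).\hfill$\Box$

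\bigskip

\noindent{\it Proof of Corollary \ref{cor:20}.} Let $R$ be the quotient, by a minimal prime, of the completed local ring of $T$ at the given point. The module of continuous differentials of $R$ agrees with the pull-back of $\Omega_T$ over the fraction field of $R$. So the generic rank of the Kodaira--Spencer map can be computed over $R$. By Theorem \ref{thm:main1}, the classifying homomorphism $B\to R$ factors through $B_L$, for a lattice $L$ of rank two. By Lemma \ref{lem:lift}(i), $B_L$ is a power series ring in $20$ variables. The bound follows from the functoriality of the Kodaira--Spencer class.

On the other hand, take any positive definite $L\subset N$ of rank two. The restriction of $\ku_\bullet$ to $B_L$ is algebraizable. By \cite{Toen}, the resulting smooth and proper dg algebra is defined, as a smooth and proper dg algebra, over a finitely generated $\CC$-subalgebra of $B_L$. The spectrum $T$ of this subalgebra is an irreducible variety, and $\kd_0$ is the fibre at the image of the closed point. The Kodaira--Spencer map over $B_L$ has rank $20$ and factors through that of $T$.\hfill$\Box$

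\begin{ex}\label{ex:Groth}
By Lemma \ref{lem:lift}(i), the kernel of the period over $B_L$ is the saturation of $L$.

(i) Let $H$ be an ample line bundle on $X$, with $H^2=2d$, and let $L$ be spanned by $v(\ko_X)$ and $v(H)$. Both $\ko_X$ and $H$ lift to all orders over the $20$-dimensional ring $B_L$. The discriminant of $L$ is $4-(d+2)^2<0$, so this deformation is not algebraizable.

(ii) Let $L$ be positive definite of rank two. The deformation over $B_L$ is algebraizable. By Lemma \ref{lem:lift}(ii), no spherical object and no skyscraper sheaf lifts to it.
\end{ex}

\begin{remark}\label{rmk:limits}
The proof uses stability conditions on $\kd_0$ over the whole of $\kp_0^+$, and not only near the large volume limit. For this reason, although Theorem \ref{thm:main2} holds in any dimension, we do not obtain the analogous criterion for hyperk\"ahler manifolds. Neither do we claim that every smooth and proper specialization of a K3 category carries a stability condition.
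\end{remark}

\section{Two applications}\label{sec:examples}

\subsection{K3 surfaces of Picard rank one}\label{subsec:rankone}

Assume that $\Pic(X)=\ZZ H$, with $H$ ample and $H^2=2d$. Extending $\varpi$ linearly, we can encode the period of a formal deformation over $R$ in the polynomial
\[
q(z):=\varpi(\exp(zH))=\varpi(1,0,0)+\varpi(0,H,0)\,z+d\,\varpi(0,0,1)\,z^2\in R[z].
\]

\begin{prop}\label{prop:rankone}
Let $\kd_\bullet$ be a formal deformation of $\Db(X)$ over a domain $R$.

{\rm (i)} $\kd_\bullet$ is algebraizable if and only if $q=fq_0$, where $f\in R$ and $q_0\in\QQ[z]$ is a quadratic polynomial without real roots.

{\rm (ii)} If $\kd_\bullet$ is algebraizable and $\varpi(v)=0$ for some non-zero $v$ with $v^2\leq0$, then $\kd_\bullet$ is induced by a deformation of the polarized surface $(X,H)$.
\end{prop}

\begin{proof}
The lattice $N(X)$ has signature $(2,1)$. Hence $\ker(\varpi)$ contains a positive plane if and only if $\varpi=f\cdot(u,-)$, for some $f\in R$ and some $u=(r,kH,s)\in N(X)$ with $u^2<0$. The polynomial $(u,\exp(zH))=-drz^2+2dkz-s$ has discriminant $2d\,u^2$. Thus (i) follows from Theorem \ref{thm:main1}.

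In (ii), $v$ does not lie in the positive plane, so $\varpi=0$ and $B\to R$ factors through $B_{N(X)}$. The deformation space of $(X,H)$ maps to $\Spf(B_{N(X)})$ by Lemma \ref{lem:lift}(ii). Both germs are smooth of dimension $19$, and the differential is injective because $H^1(X,T_X)\subset\HH^2(X)$. So this map is an isomorphism.
\end{proof}

Thus the maximal algebraic germs through $\Db(X)$ correspond to the imaginary quadratic points of the upper half plane, and any two of them meet exactly along the deformations of $(X,H)$. Moreover, a deformation over $\CC[[t]]$ to which $\ko_X$ lifts, such as a quantization of $\ko_X$ as a sheaf of algebras, is algebraizable only if it is induced by a commutative projective family.

\subsection{Cubic fourfolds}\label{subsec:cubics}

Let $Y\subset\mathbb{P}^5$ be a smooth cubic and let
\[
\Ku(Y):=\langle\ko_Y,\ko_Y(1),\ko_Y(2)\rangle^\perp\subset\Db(Y)
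\]
be its Kuznetsov component \cite{Kuz}. It has the Serre functor and the Hochschild groups of a K3 surface. Its algebraic Mukai lattice $N(Y)$ has two positive directions, and contains a copy of $A_2$ spanned by the classes of the projections of twisted structure sheaves of a line. For a very general cubic, $N(Y)=A_2$ (see \cite{AT}). The cubic accounts for only $20$ of the $22$ formal moduli of $\Ku(Y)$; the meaning of the remaining ones is discussed in \cite[Sect.\ 9]{Huy}.

\begin{prop}\label{prop:cubic}
{\rm (i)} Theorem \ref{thm:main1} and Corollary \ref{cor:20} hold with $\Db(X)$ and $N(X)$ replaced by $\Ku(Y)$ and $N(Y)$.

{\rm (ii)} If $N(Y)=A_2$ and $R$ is reduced, then a formal deformation of $\Ku(Y)$ over $R$ is algebraizable if and only if it is induced by a deformation of $Y$.
\end{prop}

\begin{proof}
Theorem \ref{thm:known} holds for $\Ku(Y)$ by \cite{BLMNPS}: part (i) is Theorem 29.1 there, part (ii) follows from Theorems 29.2 and 21.25, and part (iii) is contained in Proposition 33.1 and its proof. Apart from this theorem and the numerical properties just recalled, Section \ref{sec:formal} used the surface $X$ only in Step 3 of the proof of Proposition \ref{prop:alg}. There, one applies \cite[Thm.\ 1.2]{MS} to the composition of $\Psi_0$ with the projection $\Db(Y)\to\Ku(Y)$, which is a Fourier--Mukai functor. This proves (i).

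In the situation of (ii), the criterion says that $\varpi(A_2)$ is contained in every minimal prime, i.e.\ that $B\to R$ factors through $B_{A_2}$. Lines deform with $Y$, so the deformation space of $Y$ maps to $\Spf(B_{A_2})$ by Lemma \ref{lem:lift}(ii). Both germs are smooth of dimension $20$. By the infinitesimal Torelli Theorem for cubics, $H^1(Y,T_Y)$ acts faithfully on $H^{3,1}(Y)=\HH_2(\Ku(Y))$, and this action factors through $\HH^2(\Ku(Y))$. Hence the differential is injective, and the two germs are isomorphic.
\end{proof}

\end{document}
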